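\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\def\H{{\cal H}}
\def\G{{\cal G}}
\def\A{{\cal A}}
\def\I{{\cal I}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}
\def\cL{{\cal L}}
\def\cE{{\cal E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}
\title{Matchings vs hitting sets in hereditary classes:\\
a characterization of linear bounds and of linear $\epsilon$-nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider any class of hyper-graphs that is closed under deleting vertices and
edges. We show that the minimum size of a hitting set is linear in the maximum
size of a matching throughout the class if and only if this is so for those
members in which every vertex lies in at most two edges. We also show that the
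class has $\epsilon$-nets of size $O(1/\epsilon)$ if and only if it does not
contain nearly regular linear hyper-graphs with arbitrarily large degrees and
edge sizes. In particular, a class has linear $\epsilon$-nets exactly when its
dual does. The quantitative form of these results gives $\epsilon$-nets of size
$\frac1\epsilon(\log^*\frac1\epsilon)^{O(1)}$ for points and fat triangles.
\end{abstract}

\section{Introduction}

Let $\H=(V,E)$ be a finite hyper-graph. Write $\tau(\H)$ for the least number of
vertices that hit all the edges, and $\nu(\H)$ for the largest number of pairwise
disjoint edges. The linear programming relaxations of these two parameters are
dual to each other. If $\tau^*(\H)$ is their common value, then
$$\nu(\H)\le\tau^*(\H)\le\tau(\H).$$
We ask when these inequalities can be reversed up to a constant factor. A
\emph{sub-hyper-graph} of $\H$ is obtained by choosing some of the edges and
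intersecting them with a subset of $V$. In other words, it is a submatrix of the
incidence matrix. A class is \emph{hereditary} if it is closed under taking
sub-hyper-graphs. The hyper-graphs defined by finite point sets and geometric
ranges of a given kind always form such a class.

Chan and Har-Peled~\cite{CH12} proved that $\tau=O(\nu)$ for points and
pseudo-discs. Moran and Pinchasi~\cite{MP15} proved the same for half-spaces in
$\mathbb{R}^3$, and they discussed two examples in which $\nu=1$ and $\tau$ is
large. The first is a finite projective plane. The second, which they realized
by half-spaces in $\mathbb{R}^4$, is the dual of a complete graph: $n$ sets, with
a separate common vertex for every two of them.

We show that every failure of a linear bound is caused by an example of one of
these two kinds. If $\tau/\nu$ is unbounded in a hereditary class, then it is
already unbounded on duals of graphs in the class. The ratio $\tau/\tau^*$ is
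unbounded if and only if the class contains hyper-graphs that resemble
projective planes in the following weak sense: two edges share at most one
vertex, and both the degrees and the edge sizes are large and nearly constant.

There are two classical results in the spirit of the first statement. Berge and
Las Vergnas~\cite{BL70} showed that $\tau=\nu$ throughout a hereditary class if
and only if it contains no odd cycle. Ding, Seymour and Winkler~\cite{DSW94}
showed that $\tau$ is bounded by \emph{some} function of $\nu$ if and only if the
dual of some complete graph is excluded. For linear bounds, and for linear
$\epsilon$-nets, the earlier results that we know of give sufficient
conditions~\cite{MSW90,PR08,V10,CGKS12} or treat particular
counterexamples~\cite{A12,PT13,BS18,HS26}. The closest work is that of Keller and
Smorodinsky~\cite{KS25}, who ask in which settings these two linear bounds hold.
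They derive linear $\epsilon$-nets from a linear Zarankiewicz-type bound, and an
almost linear bound on $\tau$ in terms of $\nu$ from the sparsity of Delaunay
graphs. Sparsity of these graphs is not a necessary condition, since the duals
of bipartite graphs satisfy $\tau=\nu$.

\section{Our results}

Repeated edges are allowed. Whenever $\tau$, $\tau^*$ or $\nu$ is evaluated, the
hyper-graph is assumed to have at least one edge and no empty edge. The dual of
$\H$, whose incidence matrix is the transpose of that of $\H$, is denoted by
$\H^T$. Logarithms are natural, and implied constants are absolute unless they
refer to a fixed class.

\subsection{The case of $\tau$ versus $\nu$}

Call a hyper-graph \emph{graphic} if every vertex lies in at most two edges.
Define
$$\gamma(\H)=\max\{\tau(\G)/\nu(\G)\;:\;\G\mbox{ is a graphic sub-hyper-graph of }\H\}.$$
A graphic $\G$ with $m$ edges has $m/2\le\tau^*(\G)\le\tau(\G)\le m$, and
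$\nu(\G)$ is the independence number of its intersection graph. So $\gamma$ is
bounded exactly when these graphs have independent sets of linear size. For
instance, $\gamma\le\chi$ if all of them are $\chi$-colorable.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every hyper-graph $\H$ satisfies
$$\tau(\H)\le 2^{C\gamma(\H)^C}\,\nu(\H).$$
\end{theorem}

\begin{corollary}\label{cor:main}
The following are equivalent for a hereditary class.
\begin{enumerate}
\item $\tau=O(\nu)$ for all members of the class.
\item $\tau^*=O(\nu)$ for all members of the class.
\item Every graphic member with $m$ edges has a matching of size $\Omega(m)$.
\end{enumerate}
\end{corollary}

The hyper-graphs with $\gamma=1$ are those of Berge and Las Vergnas, so
Theorem~\ref{thm:main} is an approximate version of their theorem.

\subsection{The case of $\tau$ versus $\tau^*$}

A hyper-graph is \emph{linear} if any two edges share at most one vertex. A
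\emph{$k$-configuration} is a nonempty linear hyper-graph in which all degrees
and all edge sizes are at least $k$, any two degrees differ by a factor of at
most $100$, and so do any two edge sizes. Define
\begin{align*}
\kappa(\H)&=\max\{k\;:\;\mbox{some sub-hyper-graph of $\H$ is a $k$-configuration}\},\\
\rho(\H)&=\max\{\tau(\G)/\tau^*(\G)\;:\;\G\mbox{ is a sub-hyper-graph of }\H\}.
\end{align*}
Notice that $\kappa(\H^T)=\kappa(\H)$. Let $\nu_b(\H)$ be the largest size of a
subfamily of $E$ that covers no vertex more than $b$ times.

\begin{theorem}\label{thm:upper}
For every $\H$ there is an integer $b$ with $2\le b=O(\kappa(\H)^{16})$ such that
$$\tau(\H)\le 2b\,\tau^*(\H)\qquad\mbox{and}\qquad\tau^*(\H)\le2\nu_b(\H).$$
In particular $\rho(\H)=O(\kappa(\H)^{16})$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Every $\H$ satisfies
\begin{enumerate}
\item $\gamma(\H)=\Omega(\kappa(\H)^{1/10})$, and
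\item $\rho(\H)=\Omega(\log\kappa(\H))$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} needs one more ingredient.

\begin{theorem}\label{thm:degree}
For every $\H$ and every $b\ge2$ we have
$\nu_b(\H)\le2^{O(b^2\gamma(\H))}\nu(\H)$.
\end{theorem}

These three theorems imply Theorem~\ref{thm:main}. By Theorem~\ref{thm:lower} we
have $\kappa=O(\gamma^{10})$. Theorem~\ref{thm:upper} then gives
$\tau\le4b\,\nu_b$ with $b=O(\gamma^{160})$, and Theorem~\ref{thm:degree} bounds
$\nu_b$. Theorems~\ref{thm:upper}, \ref{thm:lower} and~\ref{thm:degree} are proved
in Sections~\ref{sec:upper}, \ref{sec:lower} and~\ref{sec:degree}, respectively.

\subsection{Connection to $\epsilon$-nets}

An \emph{$\epsilon$-net}~\cite{HW87} is a set of vertices that hits every edge of
size at least $\epsilon|V|$. These edges have a fractional hitting set of weight
$1/\epsilon$, so there is always an $\epsilon$-net of size at most
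$\rho(\H)/\epsilon$.

\begin{theorem}\label{thm:nets}
The following are equivalent for a hereditary class.
\begin{enumerate}
\item All members have $\epsilon$-nets of size $O(1/\epsilon)$, for all $\epsilon>0$.
\item For some $k$, the class contains no $k$-configuration.
\item For some $b$, all members satisfy $\tau=O(\nu_b)$.
\item All members satisfy $\tau=O(\tau^*)$.
\item The duals of all members have $\epsilon$-nets of size $O(1/\epsilon)$, for all $\epsilon>0$.
\end{enumerate}
\end{theorem}

Indeed, the proof of Theorem~\ref{thm:lower} finds in every $k$-configuration,
for large $k$, a sub-hyper-graph and an $\epsilon$ for which all $\epsilon$-nets
have size $\Omega(\frac1\epsilon\log k)$. So 1 implies 2.
Theorem~\ref{thm:upper} shows that 2 implies 3, the inequality
$\nu_b\le b\tau^*$ shows that 3 implies 4, and we have seen that 4 implies 1.
Finally, condition 2 is invariant under duality, so it is also equivalent to 5.

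Quantitatively, Theorems~\ref{thm:upper} and~\ref{thm:lower} give
$$\rho(\H^T)\le2^{O(\rho(\H))}.$$
The exponential is necessary. Points and $n$ axis-parallel rectangles always have
$\rho(\H)=O(\log\log n)$, by Aronov, Ezra and Sharir~\cite{AES10}, while the
construction of Pach and Tardos~\cite{PT13} has $\rho(\H^T)=\Omega(\log n)$. For
this example our bounds force $\kappa=(\log n)^{\Theta(1)}$. Hence the logarithm in
Theorem~\ref{thm:lower} is best possible, and the bound on $\rho$ in
Theorem~\ref{thm:upper} is best possible up to the value of the exponent.

The grid $[k]\times[2k^2]$, with the lines $y=ax+a'$ for $a\in[k]$ and
$a'\in[k^2]$, contains a $\lceil k/3\rceil$-configuration (see
Lemma~\ref{lem:prune}). Our lower bound therefore includes the recent theorem of
Hoshen and Samotij~\cite{HS26}, conjectured by Alon~\cite{A12}, that lines in the
plane may require $\epsilon$-nets of size
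$\Omega(\frac1\epsilon\log\frac1\epsilon)$.

\subsection{A geometric application}

Suppose that the union of any $m$ of our ranges has complexity at most $mf(m)$,
where $f\ge1$ is nondecreasing. By the bound of Clarkson and Shor~\cite{CS89}, an
arrangement of $m$ ranges in general position has $O(mf(m))$ cells of depth two.
So the intersection graph of a graphic sub-hyper-graph with $m$ edges has average
degree $O(f(m))$, and Tur\'an's theorem gives $\gamma=O(f(m))$. For half-spaces in
$\mathbb{R}^3$ the function $f$ is constant, and Theorem~\ref{thm:main} recovers
the result of~\cite{MP15}. For fat triangles we obtain the following. The best
previous bound that we know of is
$O(\frac1\epsilon\log\log\frac1\epsilon)$~\cite{AES10}.

\begin{corollary}
Fix $\alpha>0$. For $0<\epsilon<1/2$, every finite set $P\subset\mathbb{R}^2$ has
an $\epsilon$-net of size
$O_\alpha\big(\frac1\epsilon(\log^*\frac1\epsilon)^{160}\big)$ with respect to the
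triangles whose angles are all at least $\alpha$.
\end{corollary}

\begin{proof}
Triangles have bounded VC dimension. Hence there is $P'\subset P$, of size
polynomial in $1/\epsilon$, such that every triangle with at least $\epsilon|P|$
points of $P$ has at least $\epsilon|P'|/2$ points of $P'$. Among the fat
triangles of this kind keep one for each trace on $P'$. This gives a hyper-graph
on $P'$ with $m=(1/\epsilon)^{O(1)}$ edges and $\tau^*\le2/\epsilon$. After a slight
enlargement, the triangles are in general position and have no point of $P'$ on
their boundaries. Aronov, de Berg, Ezra and Sharir~\cite{ABES14} proved that the
union of $m$ fat triangles has complexity $O_\alpha(m\log^*m)$. Thus
$\gamma=O_\alpha(\log^*m)$, and $\rho=O(\gamma^{160})$ by
Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

\section{The case of no large configuration}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. The idea is that, once a few
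vertices are set aside, every edge breaks into a few pieces taken from a short
list. A random partition of the vertices then halves all the edges at once.
Repeated halving is a familiar way to construct
$\epsilon$-nets~\cite{MWW93,V10,CGKS12}. The difference here is that we take a
union bound over the pieces, because the edges themselves may be too many.

An \emph{incidence} is a pair $(v,e)$ with $v\in e$.

\begin{lemma}\label{lem:prune}
Let $\G$ have $n$ vertices of degree at most $d$, $m$ edges of size at most $s$,
and $I>0$ incidences. If $nd+ms\le AI$, then $\G$ has a nonempty sub-hyper-graph
with all degrees in $[d/A,d]$ and all edge sizes in $[s/A,s]$.
\end{lemma}

\begin{proof}
Delete vertices of degree less than $d/A$ and edges of size less than $s/A$, one
at a time. If everything were deleted, we would have $I<(nd+ms)/A$.
\end{proof}

The next lemma is related to the dichotomy of Hunter, Milojevi\'c, Sudakov and
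Tomon~\cite{HMST25} between induced $C_4$-free subgraphs of large degree and small
dense subgraphs. We need to cover whole edges, and we may exclude only nearly
regular linear sub-hyper-graphs. We write $N[u]$ for the closed neighborhood of
$u$ in a graph.

\begin{lemma}\label{lem:cover}
Let $k,r\ge2$. Suppose that $\H=(V,E)$ has $n$ vertices, all its edges have size
at most $r$, and $\kappa(\H)<k$. Then there are a set $Z\subset V$ with
$|Z|\le n/r$, a graph $F$ on $V$ of maximum degree $r^{O(k)}$, and an integer
$K=O(k\log r)$ with the following property. For every edge $e$, the set
$e\setminus Z$ is covered by at most $K$ closed neighborhoods of $F$.
\end{lemma}

\begin{proof}
Put
$$s=100k,\qquad t=\lfloor\log_2(2r)\rfloor+1,\qquad K=4st,\qquad
\Delta=\lceil s(2r)^s\rceil.$$
Let $\cL$ be an inclusion-maximal family of $K$-element sets such that each member
is contained in an edge of $\H$, any two members share at most one vertex, and
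every vertex is in at most $\Delta$ members. Let $Z$ consist of the vertices that
are in exactly $\Delta$ members. Join two vertices in $F$ if they lie in a common
member. The degrees of $F$ are at most $\Delta K=r^{O(k)}$.

A $K$-element subset of $e\setminus Z$ that is independent in $F$ could be added to
$\cL$. So a maximal independent subset of $e\setminus Z$ has fewer than $K$
vertices, and their closed neighborhoods cover $e\setminus Z$. It remains to
bound $|Z|$. We assume that $|Z|>n/r$ and find a $k$-configuration in $\H$.

The family $\cL$ has $I>n\Delta/r$ incidences. The vertices whose degree in $\cL$
is less than $\Delta/(2r)$ account for at most $I/2$ of them. Divide the other
vertices into classes $U_1,\dots,U_t$, where the degrees in $U_i$ lie in
$[d_i,2d_i)$ and $d_i=2^{i-1}\Delta/(2r)$. Cut the intersection of each member with
each class into disjoint \emph{blocks} of size $s$ and a remainder of size less
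than $s$. The remainders account for at most $st|\cL|=I/4$ incidences, so the
blocks have total size at least $I/4$. Since $\sum_i d_i|U_i|\le I$, there is a
nonempty class $U=U_i$ whose blocks have total size at least $d|U|/4$, where
$d=d_i$. From now on we consider only the blocks in $U$. Any two of them share at
most one vertex, and each vertex is in at most $2d$ of them.

For each block $B$ fix an edge $e(B)\supset B$. Let $S$ contain each vertex of $U$
independently with probability $p=1/(2r)$. Call $B$ \emph{exposed} if
$e(B)\cap S=B$. This happens with probability at least $p^s(1-rp)=p^s/2$. Put
$D=dp^{s-1}$, so that $D\ge s$. Call a vertex \emph{crowded} if it lies in more
than $5D$ blocks that are contained in $S$.

Let $v\in B$ and condition on $B$ being exposed. Any other block through $v$ meets
$B$ only in $v$, so it is contained in $S$ with probability at most $p^{s-1}$. The
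expected number of such blocks in $S$ is at most $2D$. By Markov's inequality, $v$
is crowded with probability at most $1/2$.

Consider the sub-hyper-graph formed by the uncrowded vertices of $S$ and the edges
$e(B)$ with $B$ exposed. These edges are distinct, since their traces on $S$ are.
The sub-hyper-graph is linear, its degrees are at most $5D$, and its edge sizes
are at most $s$. If it has $n'$ vertices, $m'$ edges and $I'$ incidences, then
$$2\,\Ex I'\ \ge\ \Ex[sm']\ \ge\ \frac{d|U|}{4}\cdot\frac{p^s}{2}\ \ge\ \frac D8\,\Ex n'.$$
Hence $\Ex[5Dn'+sm']\le82\,\Ex I'$ and $\Ex I'>0$, so some outcome has
$5Dn'+sm'<100I'$. Lemma~\ref{lem:prune} gives a sub-hyper-graph with degrees in
$[D/20,5D]$ and edge sizes in $[k,100k]$. As $D/20\ge k$, this is a
$k$-configuration.
\end{proof}

\begin{lemma}\label{lem:halve}
Let $C_0$ be a sufficiently large absolute constant. Suppose that $\H=(V,E)$ has
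$n$ vertices and $\kappa(\H)<k$, where $k\ge2$. For every $r\ge C_0k^{16}$ there is
a partition $V=X_1\cup X_2\cup Z$ such that $|Z|\le4n/r$ and
$$|e\cap X_i|\le\frac{|e|}2+2\max(|e|,r)^{2/3}\qquad\mbox{for all $e\in E$ and $i=1,2$.}$$
\end{lemma}

\begin{proof}
An affine plane of prime order between $k$ and $2k$ is a $k$-configuration with at
most $4k^2$ vertices. So $\H$ shatters no set of size $4k^2$. By the Sauer--Shelah
lemma, its edges have at most $(N+1)^{4k^2}$ traces on any set of $N$ vertices.

Color the vertices with two colors, independently and uniformly. For each
$R\in\{r,2r,4r,\dots\}$ apply Lemma~\ref{lem:cover} to the edges of size at most
$R$. We get a set $Z_R$, a number $K=O(k\log R)$, and a graph whose closed
neighborhoods have size at most $N=R^{O(k)}$. For each edge $e$ of size at most
$R$ fix at most $K$ vertices $u_1,u_2,\dots$ whose neighborhoods cover
$e\setminus Z_R$. This partitions $e\setminus Z_R$ into the \emph{pieces}
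$$(e\cap N[u_i])\setminus\Big(Z_R\cup\bigcup_{j<i}N[u_j]\Big).$$
A piece is determined by $u_i$, by the trace $e\cap N[u_i]$, and by the set of
those $u_j$ with $j<i$ that are within distance two of $u_i$. The number of
distinct pieces for this $R$ is therefore at most
$$n\,(N+1)^{4k^2}(N^2+1)^K=n\exp\big(O(k^3\log^2R)\big).$$

Call a piece $P$ \emph{unbalanced} if more than $|P|/2+R^{2/3}/K$ of its vertices
have the same color. Since $|P|\le R$, Hoeffding's inequality bounds the
probability of this by $2\exp(-2R^{1/3}/K^2)$. For $R\ge C_0k^{16}$ the ratio
$R^{1/3}/(k^5\log^4R)$ is as large as we please, provided $C_0$ is large. Hence
the expected total size of the unbalanced pieces for this $R$ is at most $n/R$.

Let $Z$ be the union, over all $R$, of $Z_R$ and of the unbalanced pieces. Then
$\Ex|Z|\le\sum_R2n/R=4n/r$. Fix a coloring with $|Z|\le4n/r$, and let $X_1,X_2$ be
the color classes of $V\setminus Z$. Given an edge $e$, take the least $R\ge|e|$.
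The set $e\cap X_i$ is contained in the balanced pieces of $e$, so its size is at
most $|e|/2+R^{2/3}$. Finally, $R\le2\max(|e|,r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $k=\kappa(\H)+1\ge2$ and $b=\lceil C_0k^{16}\rceil$. Duplicating vertices or
edges creates no $k$-configuration, because a linear hyper-graph whose degrees and
edge sizes are at least two contains no two copies of a vertex or of an edge.

Take an optimal rational fractional hitting set $w$ and a common denominator
$r\ge b$. Replace each vertex $v$ by $rw(v)$ copies. Now there are
$n=r\tau^*(\H)$ vertices, and every edge has at least $r$ of them. Apply
Lemma~\ref{lem:halve} and delete the larger of $X_1,X_2$. At most $n'$ vertices
remain and every edge keeps at least $r'$ of them, where
$$n'=\frac n2\Big(1+\frac4r\Big),\qquad r'=\frac r2\big(1-4r^{-1/3}\big).$$
Repeat this until $r<b$. Each step multiplies $n/r$ by at most $1+O(r^{-1/3})$,
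and the values of $r$ decrease geometrically. If $C_0$ is large, the product of
all these factors is at most $2$. At the end $0<r<b$, so the remaining vertices
form a hitting set of size at most $2b\tau^*(\H)$.

Next take an optimal rational fractional matching and a common denominator
$r\ge b$. Duplicating edges gives a family of $m=r\tau^*(\H)$ edges that covers
each vertex at most $r$ times. Apply Lemma~\ref{lem:halve} to the dual of this
family and keep the larger of $X_1,X_2$. At least $m'$ edges remain and they cover
each vertex at most $r'$ times, where
$$m'=\frac m2\Big(1-\frac4r\Big),\qquad r'=\frac r2\big(1+4r^{-1/3}\big).$$
Repeat this until $r<b$. As before, we end with $m/r\ge\tau^*(\H)/2$. No edge of
$\H$ has more than $r$ surviving copies. Keeping one copy of each shows that
$\nu_b(\H)\ge\tau^*(\H)/2$.
\end{proof}

\section{The case of a large configuration}\label{sec:lower}

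In this section we prove Theorem~\ref{thm:lower}. Since $\gamma,\rho\ge1$, we may
assume that $k=\kappa(\H)$ is sufficiently large. Both parts are proved by passing
to a random subset of a configuration. We first make the edges much smaller than
the degrees. Throughout the section $A=600$ and $s=\lfloor k^{1/10}\rfloor$.

\begin{lemma}\label{lem:thin}
Every $k$-configuration has a nonempty sub-hyper-graph $\G$ with edge sizes in
$[s/A,s]$ and degrees in $[d/A,d]$, for some $d\ge s^{10}$.
\end{lemma}

\begin{proof}
Let the configuration have $n$ vertices, $m$ edges, $I$ incidences, maximum degree
$d$ and maximum edge size $s_0$. Then $nd\le100I$ and $ms_0\le100I$. Keep each
vertex independently with probability $q=s/(2s_0)$, and delete the edges that keep
more than $s$ vertices. By Markov's inequality, each incidence survives with
probability at least $q/2$. If $n'$ vertices and $I'$ incidences survive, then
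$$\Ex[n'd+ms]=qnd+2qms_0\le300qI\le A\,\Ex I'.$$
Take an outcome with $n'd+ms\le AI'$ and apply Lemma~\ref{lem:prune}.
\end{proof}

From now on $n$ and $m$ denote the numbers of vertices and edges of such a $\G$.
Counting its incidences, and counting the vertices on the edges through one
vertex, we get
\begin{equation}\label{eq:count}
\frac{nd}{As}\le m\le\frac{And}{s}\qquad\mbox{and}\qquad
n\ge\frac dA\Big(\frac sA-1\Big)\ge d.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 1]
Take $\G$ as in Lemma~\ref{lem:thin} inside the dual $\H^T$. Let $\Gamma$ be the
graph that joins two vertices of $\G$ if they lie in a common edge. Consider a set
$U$ of at least $2A^3n/s$ vertices, and let $I_U=\sum_e|e\cap U|\ge|U|d/A$. By
linearity, convexity and (\ref{eq:count}), the sum of the degrees in $\Gamma[U]$ is
$$\sum_e|e\cap U|\,(|e\cap U|-1)\ \ge\ I_U\Big(\frac{I_U}m-1\Big)\ \ge\
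\frac{|U|d}{A}(2A-1)\ \ge\ |U|d.$$

We use the procedure of Kleitman and Winston~\cite{KW82}. Given an independent set
$J$ of $\Gamma$, let $U$ be the whole vertex set and $T=\emptyset$. While
$|U|\ge2A^3n/s$, take a vertex $v$ of maximum degree in $\Gamma[U]$, breaking ties
by a fixed order, and remove it from $U$. If $v\in J$, also add it to $T$ and
remove its neighbors from $U$. At the end $J\subset T\cup U$ and $|T|\le n/d$. The
final set $U$ is determined by $T$, so there are at most $(3d)^{n/d}$ possible
final sets.

Let $S$ contain each vertex independently with probability $p=d^{-2/3}$. By
Chernoff's bound, a fixed final set has at least $12A^3pn/s$ vertices in $S$ with
probability at most $2^{-12A^3pn/s}$. Now $pn/s\ge nd^{-4/5}$, which is much larger
than $(n/d)\log(3d)$ and tends to infinity with $k$. So, with probability tending
to one, $|S|\ge3pn/4$ and all independent subsets of $S$ have size $O(pn/s)$.

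The expected number of vertices of $S$ that lie in an edge with two further
vertices of $S$ is at most $pn\cdot ds^2p^2=o(pn)$. Delete these vertices. For some
outcome we are left with a set $S'$ of at least $pn/2$ vertices that meets each
edge of $\G$ at most twice and whose independent subsets have size $O(pn/s)$.

The elements of $S'$ are edges of $\H$, and the edges of $\G$ are vertices of $\H$.
Together they form a graphic sub-hyper-graph of $\H$ without empty edges. It has
$\tau\ge|S'|/2$, and its matchings are the independent subsets of $S'$. Hence
$\gamma(\H)=\Omega(s)$.
\end{proof}

For the second part we show that a random subset of $\G$ has no small
$\epsilon$-net. Random subsets of grids were used for this purpose by Balogh and
Solymosi~\cite{BS18}. The idea of our proof is that a random half of a net $X$
reveals, for almost every vertex $y$, how often $X$ hits the edges through $y$. By
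an entropy argument, this information can identify only a few points of $X$.
Because the other points remain uncertain, the sizes $|e\cap X|$ satisfy a
one-sided form of the Chen--Stein identity for Poisson variables~\cite{C75}, and
so they are often zero. Kozma and Samotij~\cite{KoS23} use entropy and
conditioning in a similar spirit. We write $\Ent$ for Shannon entropy.

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 2]
Take $\G$ as in Lemma~\ref{lem:thin} inside $\H$, and put
$$\lambda=\frac{\log s}{16A},\qquad p=\frac\lambda s.$$
Let $S$ contain each vertex of $\G$ independently with probability $p$. Call an
edge \emph{heavy} if it has at least $\lambda/(2A)$ vertices in $S$. For each $S$
fix a smallest set $X\subset S$ that hits all heavy edges. We will show that
\begin{equation}\label{eq:goal}
\Ex|X|>c\,\Ex|S|
\end{equation}
for an absolute constant $c>0$. Then $|X|>c|S|$ for some $S$. Restrict $\G$ to this
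$S$ and put $\epsilon=\lambda/(2A|S|)$. Every $\epsilon$-net has size greater than
$c|S|=\Omega(\frac1\epsilon\log k)$, while the heavy edges have
$\tau^*\le1/\epsilon$. This proves the theorem, and also the statement used for
Theorem~\ref{thm:nets}.

Assume that (\ref{eq:goal}) fails, so that $\Ex|X|\le cpn$. Given $S$, let $T$
contain each element of $X$ independently with probability $1/2$. Among the
finitely many functions that assign to every $S$ a set $D\subset X$, choose one
that maximizes
$$4\,\Ex|D|-\Ent(D\mid T).$$
Let $\cE$ be the set of edges disjoint from $D$, and write $x_e=|e\cap X|$.

\begin{claim}\label{cl:many}
The expected number of edges $e\in\cE$ with $x_e\le4cA\lambda$ is at least $m/2$.
\end{claim}

\noindent\emph{Proof of the claim.}
Comparison with $D=\emptyset$ gives $\Ent(D\mid T)\le4\,\Ex|D|$. The set $T\cup D$
is contained in $S$, so it equals any given set $Y$ with probability at most
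$p^{|Y|}$. Hence
$$\Ent(T\cup D)\ \ge\ \Ex|T\cup D|\log\frac1p\ =\ \Big(\Ex|T|+\frac12\Ex|D|\Big)\log\frac1p.$$
Gibbs' inequality, applied with the distribution $Y\mapsto p^{|Y|}/(1+p)^n$, gives
$\Ent(T)\le\Ex|T|\log\frac1p+pn$. Since
$\Ent(T\cup D)\le\Ent(T)+\Ent(D\mid T)$, we obtain
$$\Big(\frac12\log\frac1p-4\Big)\Ex|D|\le pn.$$
For large $s$ this implies $\Ex|D|\le4pn/\log s=n/(4As)$. By (\ref{eq:count}), the
expected number of edges that meet $D$ is at most $m/4$. Also
$\Ex\sum_ex_e\le d\,\Ex|X|\le cA\lambda m$, so the expected number of edges with
$x_e>4cA\lambda$ is at most $m/4$. This proves the claim.

\medskip

For integers $j\ge0$ define
$$\varphi(j)=\int_0^1z^j\exp(-12\lambda z)\,dz,\qquad
\psi(j)=\int_0^1(2z-1)^j\exp(-12\lambda z)\,dz.$$
Then $0\le\varphi\le1$ and $|\psi|\le1$. If $i$ is binomial with parameters $j$ and
$1/2$, then $\Ex\,\psi(i)=\varphi(j)$. Integration by parts gives
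\begin{equation}\label{eq:stein}
j\,\varphi(j-1)\ge12\lambda\,\varphi(j)\qquad\mbox{for }j\ge1.
\end{equation}
For every vertex $y$ of $\G$ put
$$u(y)=\sum_{e\in\cE,\ y\in e}\varphi\big(|(e\cap X)\setminus\{y\}|\big),\qquad
\tilde u(y)=\sum_{e\in\cE,\ y\in e}\psi\big(|(e\cap T)\setminus\{y\}|\big).$$
Because $\G$ is linear, the sets $e\setminus\{y\}$ in these sums are disjoint. So,
given $S$, the terms of $\tilde u(y)$ are independent and their sum has mean
$u(y)$. Therefore $\Ex|u(y)-\tilde u(y)|\le\sqrt d$.

Round $u(y)$ and $\tilde u(y)$ up to the grid $\theta+d^{3/4}\mathbb{Z}$. For a
uniformly random shift $\theta$ the two results differ with probability at most
$d^{-1/4}$. For each $y$ fix a shift for which this bound holds, and let $w(y)$ be
the rounded value of $u(y)$. Then
$$0\le u(y)\le w(y)\le u(y)+d^{3/4}.$$
The variable $w(y)$ takes at most $d^{1/4}+2$ values, and $\tilde u(y)$ is a
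function of $(T,D)$. By Fano's inequality,
$\Ent(w(y)\mid T,D)=O(d^{-1/4}\log d)\le d^{-1/5}\le s^{-2}$. Let $W$ consist of $D$
and of all the values $w(y)$. It is a function of $S$, and
\begin{equation}\label{eq:W}
\Ent(W\mid T)\le\Ent(D\mid T)+n/s^2.
\end{equation}
Define $q_y=\Pr[y\in X\mid W]$ and $B=\{y\notin D:q_y>1/2\}$. Both are functions
of $W$.

\begin{claim}\label{cl:few}
$\Ex|B|\le n/s^2$.
\end{claim}

\noindent\emph{Proof of the claim.}
The set $D'=D\cup(B\cap X)$ is a function of $S$ and is contained in $X$. By the
definition of $B$ we have $\Ex|D'|\ge\Ex|D|+\frac12\Ex|B|$. Given $W$, there are at
most $2^{|B|}$ possibilities for $D'$. So (\ref{eq:W}) gives
$\Ent(D'\mid T)\le\Ent(D\mid T)+n/s^2+\Ex|B|$. The choice of $D$ now implies
$2\,\Ex|B|\le n/s^2+\Ex|B|$, as claimed.

\medskip

We estimate $\Ex\sum_{y\in X}u(y)$ in two ways. Put
$M=\Ex\sum_{e\in\cE}\varphi(x_e)$. An edge with $x_e=0$ is not heavy. By Chernoff's
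bound, each edge fails to be heavy with probability at most
$\delta=\exp(-\lambda/(8A))$. Hence, by (\ref{eq:stein}),
\begin{equation}\label{eq:below}
\Ex\sum_{y\in X}u(y)\ =\ \Ex\sum_{e\in\cE,\ x_e\ge1}x_e\,\varphi(x_e-1)\ \ge\
12\lambda(M-\delta m).
\end{equation}

For the upper bound, the vertices of $D$ contribute nothing and those of $B$
contribute at most $d$ each. For a value of $W$ with $y\notin B\cup D$ we have
$q_y\le1/2$, and therefore
\begin{align*}
\Ex[\mathbf{1}_{y\in X}\,u(y)\mid W]&\le q_yw(y)\le2q_y(1-q_y)w(y)\\
&\le2q_y\,\Ex[\mathbf{1}_{y\notin X}\,u(y)\mid W]+2q_yd^{3/4}.
\end{align*}
Write $q(e)=\sum_{y\in e}q_y=\Ex[x_e\mid W]$. Notice that
$\sum_{y\notin X}q_yu(y)\le\sum_{e\in\cE}q(e)\varphi(x_e)$. Summing over $y$ gives
$$\Ex\sum_{y\in X}u(y)\ \le\ d\,\Ex|B|+2d^{3/4}\,\Ex|X|+2\,\Ex\sum_{e\in\cE}q(e)\varphi(x_e).$$
By Claim~\ref{cl:few} and (\ref{eq:count}), the first two terms are at most $Am/s$
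and $2A\lambda d^{-1/4}m$. Each of these is at most $\delta m$ when $s$ is large.
For the third term, Jensen's inequality and $x_e\le|e\cap S|$ give
$$\Ex\,(q(e)-3\lambda)_+\ \le\ \Ex\,(|e\cap S|-3\lambda)_+\ \le\
\Ex\exp(|e\cap S|-3\lambda)\ \le\ \exp(-\lambda)\ \le\ \delta.$$
As $\varphi\le1$, it follows that
\begin{equation}\label{eq:above}
\Ex\sum_{y\in X}u(y)\le6\lambda M+4\delta m.
\end{equation}
Since $\lambda\ge1$, inequalities (\ref{eq:below}) and (\ref{eq:above}) imply
$M\le3\delta m$.

On the other hand, let $a=1/(1000A)$, and choose $c$ so that
$4cA\log(1/a)\le1/(32A)$. For $j\le4cA\lambda$, integrating over $[a,2a]$ gives
$$\varphi(j)\ge a^{j+1}\exp(-24a\lambda)\ge a\exp(-\lambda/(16A))=a\sqrt\delta.$$
By Claim~\ref{cl:many}, $M\ge a\sqrt\delta\,m/2$. This contradicts $M\le3\delta m$,
because $\delta$ tends to zero as $k$ grows. So (\ref{eq:goal}) holds.
\end{proof}

\section{The case of bounded degree}\label{sec:degree}

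In this section we prove Theorem~\ref{thm:degree}. Write $\gamma=\gamma(\H)$. Two
members of a family $\A$ of edges are \emph{adjacent in $\A$} if some vertex lies
in both of them and in no other member of $\A$.

\begin{lemma}\label{lem:adj}
Every family $\A$ of edges of $\H$ has a subfamily of size at least
$|\A|/(2\gamma)$ no two members of which are adjacent in $\A$.
\end{lemma}

\begin{proof}
Restrict $\A$ to the vertices that it covers at most twice. The members that
become empty are adjacent to nothing, and we take all of them. If there are $m>0$
other members, they form a graphic hyper-graph with $\tau\ge m/2$. It has a
matching of size at least $m/(2\gamma)$, and we take this as well.
\end{proof}

Two members of this subfamily may still intersect, at a vertex that lies in a
third member of $\A$. We remove these third members in stages. Call a family
\emph{$j$-thin} if every two intersecting members have a common vertex that lies in
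at most $j$ other members.

\begin{lemma}\label{lem:guards}
Let $j\ge1$. Every $j$-thin family $\A$ of $m\ge1$ edges of $\H$ has a $(j-1)$-thin
subfamily of size at least $2^{-O(j\gamma)}m$.
\end{lemma}

\begin{proof}
For each intersecting pair fix a common vertex as in the definition. Call the
other members through this vertex the \emph{guards} of the pair. Put
$$\eta=\frac1{100j\gamma},\qquad p=\frac{\exp(-2/\eta)}{j},\qquad a=\lceil\eta pm\rceil.$$
If $\eta pm<1$, a single edge is the required subfamily. So assume that
$\eta pm\ge1$. Then $pm\ge100$ and $a\le2\eta pm$.

Call $\cT\subset\A$ \emph{rich} if it contains $a$ intersecting pairs whose sets of
guards are disjoint from each other and from $\cT$. For each rich $\cT$ fix $a$
such pairs. Let $\cS$ contain each member of $\A$ independently with probability
$p$. The probability that $\cS$ contains some rich $\cT$, together with a guard of
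each of its $a$ fixed pairs, is at most
$$\sum_{\cT\subset\A}p^{|\cT|}(jp)^a\le\exp(pm)\exp(-2pm)=\exp(-pm).$$
Also $\Pr[|\cS|<pm/2]\le\exp(-pm/8)$. Fix $\cS$ for which neither event occurs.

By Lemma~\ref{lem:adj} there is $\I\subset\cS$, with $|\I|\ge pm/(4\gamma)$, no two
members of which are adjacent in $\cS$. Every intersecting pair in $\I$ has a guard
in $\cS$. Hence $\I$ has no rich subfamily.

Take a maximal collection of intersecting pairs in $\I$ with pairwise disjoint sets
of guards. Draw an arc from one pair to another if a member of the first is a
guard of the second. This directed graph has no loops and its out-degrees are at
most two, so it is $5$-colorable. The union of $a$ pairs of one color would be
rich. So the collection has fewer than $5a$ pairs, and the total number of their
guards is at most $5aj\le pm/(10\gamma)$.

Delete all these guards from $\I$. At least $pm/(8\gamma)$ members remain. By
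maximality, every intersecting pair in $\I$ has a guard that is also a guard of a
pair in the collection. So at most $j-1$ of its guards remain, and the remaining
family is $(j-1)$-thin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
A family of $\nu_b(\H)$ edges that covers each vertex at most $b$ times is
$(b-2)$-thin. Applying Lemma~\ref{lem:guards} $b-2$ times, we get a $0$-thin
subfamily of size at least $2^{-O(b^2\gamma)}\nu_b(\H)$. In a $0$-thin family any
two intersecting members are adjacent. Lemma~\ref{lem:adj} therefore finds in it a
matching that contains at least a $1/(2\gamma)$ fraction of its members.
\end{proof}

\noindent{\bf Remark.} Theorem~\ref{thm:degree} is the only step in the proof of
Theorem~\ref{thm:main} that loses more than a polynomial in $\gamma$. We do not
know whether $\tau(\H)/\nu(\H)$ is always bounded by a polynomial in $\gamma(\H)$.

\end{document}
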